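\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\begin{document}

\title[A Finitely Presented Group with Irrational Algebraic Growth]
{A Finitely Presented Group Whose Growth Series\\ Is Algebraic but Not Rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Growth series of groups are often rational and sometimes transcendental. Parry showed in 1992 that they can also be irrational algebraic functions, but his groups are not finitely presented. We construct a finitely presented group with an irrational algebraic growth series. A variant of the construction gives a finitely presented linear group whose growth rate is a transcendental number.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set, closed under inverses, and let $|g|$ be the length of a shortest word representing $g$. The \emph{growth series} of $G$ is
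\[S_G(x)=\sum_{g\in G}x^{|g|},\]
and the \emph{growth rate} is the reciprocal of its radius of convergence. See de la Harpe \cite[Chapter VI]{harpe} for an introduction.

The growth series is rational for every generating set when $G$ is hyperbolic, by an argument of Cannon \cite{cannon}, when $G$ is virtually abelian \cite{benson}, and when $G$ is the integer Heisenberg group \cite{duchin}. On the other hand, Stoll \cite{stoll} proved that the five-dimensional Heisenberg group has a transcendental growth series in its standard generators.

In 1992 Parry \cite{parry} found groups between these extremes. He showed that certain wreath products, such as $(\Z/2\Z)\wr F_2$, have growth series that are algebraic but not rational. By a theorem of Baumslag \cite{baumslag}, these groups are not finitely presented. This leaves the problem of whether a finitely presented group can have an irrational algebraic growth series. To our knowledge the problem has remained open.

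In this paper we show that the answer is yes. Let $G$ have generators $a,b,\sigma,u,v,z$ and relations
\begin{equation}\label{e-pres}
uvu^{-1}v^{-1}=z,\qquad a\sigma a^{-1}\sigma^{-1}=z,
\end{equation}
together with the relations saying that every pair of generators other than $\{u,v\}$, $\{a,\sigma\}$, and $\{a,b\}$ commutes. We give a generating set of $80$ elements for which $S_G(x)$ is a rational function plus
\begin{equation}\label{e-main}
\frac{(1+x)(13+99x+75x^2+5x^3)}{(1-x)^4(1-3x)^2}\sqrt{(1-x)(1-3x)(1+3x^2)}.
\end{equation}
The numbers of short elements are given in the following table:
\[
\begin{array}{c|rrrrr}
n&0&1&2&3&4\\ \hline
|g|=n&1&80&1294&10246&55092\\
|g|\le n&1&81&1375&11621&66713
\end{array}
\]

The summation method of Section 3 follows the work of Gessel and Xin \cite{gx} on pairs of Dyck paths of nearly equal height. They wrote the generating function for paths of height at most $h$ as a rational function of $C^h$, where $C$ is an algebraic series. Their sums over $h$ then became rational functions of $C$ plus multiples of the Lambert series $\sum_h C^h/(1-C^h)$, and the Lambert series cancelled. An element $w$ of a free group also traces a path, with a range $\rho(w)$. We shall see that $\sum_w f(\rho(w))x^{|w|}$ is an algebraic function plus a Lambert series whose coefficients are the second differences of $f$. We build an extension of the free group in which the number of short elements lying over $w$ is an exactly linear function of $\rho(w)$. The main obstacle is that a word may make a detour in order to enlarge its range. The generators $u$ and $v$ are there to make detours useless.

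By letting only part of the Lambert series cancel, we also obtain a growth series that is expressed by a modular form. This leads to a finitely presented linear group with a transcendental growth rate.

Finitely generated groups with transcendental growth rates exist because there are uncountably many growth rates (Erschler \cite{erschler}). Computability arguments, like the one that Bodart \cite{bodart} used for the spectral radius, apply to finitely presented groups with unsolvable word problem. We know of no earlier finitely presented example with solvable word problem. Like Parry's results, ours concern particular generating sets.

\section{The Main Theorem}

All intervals in this paper are intervals of integers, and the \emph{width} of $[\alpha,\beta]$ is $\beta-\alpha$. If $U$ is a subset of a group, then $U^r$ is the set of products of $r$ elements of $U$.

Let $A$ and $K$ be groups with given finite generating sets, let $\langle a\rangle$ be infinite cyclic, and let
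\[\Gamma=(\langle a\rangle\times A)*K.\]
We generate $\Gamma$ by $a^{\pm1}$ and the generators of $A$ and $K$, and we write $W=S_\Gamma(x)$. The main theorem needs only the free group $F_2=\langle a\rangle*\langle b\rangle$, for which $A$ is trivial and $W=(1+x)/(1-3x)$. Later we use $\Z^2*(\Z/2\Z)$.

Let $\phi\colon\Gamma\to\Z$ be the homomorphism that sends $a$ to $1$ and sends $A$ and $K$ to $0$. The \emph{levels} of a word $\omega$ are the values of $\phi$ on its prefixes, including the empty prefix. They form an interval $I(\omega)$.

\begin{lem}\label{l-detour}
All shortest words for an element $w\in\Gamma$ have the same interval of levels $I(w)$. If $\omega$ is any word for $w$, then $I(\omega)\supseteq I(w)$, and the length of $\omega$ is at least $|w|+2\,|I(\omega)\setminus I(w)|$.
\end{lem}

\begin{proof}
Cut $\omega$ into maximal blocks of letters from the same free factor. If some block is not a shortest word in its factor, replace it with a shortest word, possibly empty. For a block in $K$ this does not change the set of levels. A block in $\langle a\rangle\times A$ that goes from level $i$ to level $j$ is replaced with one that visits exactly the levels between $i$ and $j$. Each level that is lost accounts for at least two letters $a^{\pm1}$ that are saved.

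Each replacement shortens the word, so the process ends. The blocks of the final word represent the factors of the normal form of $w$ in the free product. Hence this word has length $|w|$, and its interval of levels depends only on $w$. If $\omega$ is a shortest word, then no replacement is made.
\end{proof}

The \emph{range} $\rho(w)$ is the width of $I(w)$.

Next let $H$ be the Heisenberg group, that is, $\Z^3$ with the product
\[(p,q,t)(p',q',t')=(p+p',\,q+q',\,t+t'+pq').\]
Let $u=(1,0,0)$, $v=(0,1,0)$, and $z=(0,0,1)$. Then $z=uvu^{-1}v^{-1}$ is central. Let $U$ be the set of the $17$ elements of length at most $2$ in $u^{\pm1},v^{\pm1}$, so that $U^r$ is the ball of radius $2r$. The growth series of $H$ in these generators is rational \cite{shapiro,duchin}, so $\sum_r|U^r|x^r$ is rational. The shape of the balls is also known (see Blach\`ere \cite{blachere}), but we prove what we need.

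\begin{lem}\label{l-heis}
The set $\{t:(p,q,t)\in U^r\}$ is a nonempty interval if $|p|+|q|\le 2r$, and is empty otherwise. Moreover, $U^rz^t\subseteq U^{r+2}$ for $|t|\le r$.
\end{lem}

\begin{proof}
The automorphisms that send $(p,q,t)$ to $(-p,q,-t)$ and to $(p,-q,-t)$ preserve $U$, so we may assume that $p,q\ge0$. The set is clearly empty if $p+q>2r$. Otherwise let
\[k=\lfloor(2r-p-q)/2\rfloor,\qquad M=\max\{(p+i)(q+j): i,j\ge0,\ i+j=k\}.\]
We claim that the set is $[pq-M,M]$.

A word of length at most $2r$ for $(p,q,t)$ contains the letters $u$, $u^{-1}$, $v$, $v^{-1}$ respectively $p+i$, $i$, $q+j$, $j$ times, where $i+j\le k$. The first coordinates of its prefixes fill an interval $[\alpha,\beta]$ with $\alpha\le0$ and $\beta-\alpha\le p+i$. Therefore
\[t\le(q+j)\beta-j\alpha\le(q+j)(\beta-\alpha)\le M.\]
Reversing a word changes $t$ to $pq-t$, so also $t\ge pq-M$. For suitable $i$ and $j$, the word $v^{-j}u^{p+i}v^{q+j}u^{-i}$ has $t=M$. We can pass from it to its reversal by exchanging adjacent letters, and each exchange changes $t$ by at most $1$. This proves the claim.

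When $r$ is replaced with $r+2$, the number $k$ increases by $2$. Increasing both $i$ and $j$ by $1$ shows that $M$ increases by at least $p+q+k+1$. Since $p+q+2k\ge2r-1$, this is more than $r$.
\end{proof}

We now define our groups. Fix $m\ge1$ and let $N=\Z^m\times H$, where $\Z^m$ has the multiplicative basis $\sigma_0,\dots,\sigma_{m-1}$. Define central elements $\sigma_i$ of $N$ for all $i\in\Z$ by
\[\sigma_{i+m}=\sigma_iz.\]
There is an automorphism $\tau$ of $N$ that fixes $H$ pointwise and sends every $\sigma_i$ to $\sigma_{i+1}$. Let
\[G(\Gamma,m)=N\rtimes\Gamma,\qquad\text{where }w\nu w^{-1}=\tau^{\phi(w)}(\nu)\text{ for }w\in\Gamma,\ \nu\in N.\]
Since $N$ is finitely presented, $G(\Gamma,m)$ is finitely presented whenever $\Gamma$ is. It embeds in the direct product of $\Gamma$ and the polycyclic group $N\rtimes_\tau\Z$, so it is linear over $\mathbb C$ whenever $\Gamma$ is. The group \eqref{e-pres} is $G(F_2,1)$.

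For an interval $J$, let $\Sigma_J=\{1\}\cup\{\sigma_i^{\pm1}:i\in J\}$. \emph{We generate $G(\Gamma,m)$ by the generators of $\Gamma$ together with the nontrivial elements of $\Sigma_{[0,m]}U$.} Projecting to $\Gamma$ shows that the elements of $\Gamma$ keep their lengths, and that $|\nu w|\ge|w|$ for all $\nu\in N$ and $w\in\Gamma$.

\begin{lem}\label{l-fiber}
Let $w\in\Gamma$, let $I(w)=[\alpha,\beta]$, and let $J=[\alpha,\beta+m]$. Then for $r\ge0$,
\[\{\nu\in N:|\nu w|\le|w|+r\}=\Sigma_J^r\,U^r.\]
\end{lem}

\begin{proof}
A word for $\nu w$ is obtained from a word $\omega$ for $w$ by inserting letters from $\Sigma_{[0,m]}U$. A letter inserted at level $i$ contributes its image under $\tau^i$, which can be any element of $\Sigma_{[i,i+m]}U$. The element $\nu$ is the product of these contributions in order.

Suppose that $\nu\in\Sigma_J^rU^r$, and let $\omega$ be a shortest word for $w$. Each of the $r$ factors from $\Sigma_J$ is available at some point of $\omega$. These factors are central in $N$, so we may arrange them in the order of these points and then pair them with the $r$ factors from $U$. Thus $|\nu w|\le|w|+r$.

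Conversely, take a word of length at most $|w|+r$ for $\nu w$, with $s$ inserted letters, and let $e=|I(\omega)\setminus I(w)|$. By Lemma \ref{l-detour}, $s+2e\le r$. Every $\sigma_i$ that occurs in a contribution has $i$ within distance $e$ of $J$. Since $J$ contains at least $m$ consecutive integers, $\sigma_i=\sigma_{i'}z^{t'}$ for some $i'\in J$ and $|t'|\le e$. Hence $\nu\in\Sigma_J^sU^sz^t$ for some $t$ with $|t|\le es$. Applying Lemma \ref{l-heis} $e$ times gives $U^sz^t\subseteq U^{s+2e}\subseteq U^r$, so $\nu\in\Sigma_J^rU^r$.
\end{proof}

To count these sets, we write $\|k\|=\sum_j|k_j|$ for $k=(k_0,\dots,k_{m-1})\in\Z^m$, and we put
\[n_r=\sum_{\|k\|\le r}1,\qquad n'_r=\sum_{\|k\|\le r}|k_0|,\qquad n''_r=\sum_{\|k\|\le r}2\Bigl\lfloor\frac{r-\|k\|}2\Bigr\rfloor.\]
With $Z=(1+x)/(1-x)$, the generating functions of these three sequences are $Z^m/(1-x)$, $2xZ^{m-1}/(1-x)^3$, and $2x^2Z^{m-1}/(1-x)^3$. Let $d_r=8r^2+4r+1$, the number of pairs $(p,q)$ with $|p|+|q|\le2r$, and let
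\[P=\sum_{r\ge0}n_r|U^r|x^r,\qquad Q_1=\sum_{r\ge0}n'_rd_rx^r,\qquad Q_2=\sum_{r\ge0}n''_rd_rx^r.\]
These series are rational, being coefficientwise products of rational series. Their coefficients grow polynomially, so they converge for $|x|<1$.

\begin{lem}\label{l-count}
For $G=G(\Gamma,m)$ we have
\[\frac{S_G(x)}{1-x}=\sum_{w\in\Gamma}x^{|w|}\Bigl(P+\bigl(\rho(w)+1\bigr)Q_1+\bigl(\lfloor\rho(w)/m\rfloor+1\bigr)Q_2\Bigr).\]
\end{lem}

\begin{proof}
The coefficient of $x^n$ on the left is the number of elements of length at most $n$. By Lemma \ref{l-fiber}, the left side is therefore $\sum_w\sum_rx^{|w|+r}|\Sigma_J^rU^r|$, where $J$ depends on $w$.

Fix $w$ and let $h=\rho(w)$, so that $J$ has $h+m+1$ elements. For $0\le j<m$, let $\ell_j$ be the width of the interval $\{t:j+mt\in J\}$, and let $\ell=\max_j\ell_j$. Then $\sum_j\ell_j=h+1$ and $\ell=\lfloor h/m\rfloor+1$.

An element of $\Sigma_J^r$ has the form $z^t\prod_j\sigma_j^{k_j}$ with $\|k\|\le r$. Its nontrivial factors consist of $|k_j|$ factors with the sign of $k_j$ and index congruent to $j$ modulo $m$, for each $j$, together with at most $\lfloor(r-\|k\|)/2\rfloor$ pairs $\sigma_i\sigma_{i'}^{-1}$ with $i\equiv i'\pmod m$. The possible values of such a pair are the $z^t$ with $|t|\le\ell$. A sum of intervals is an interval, so for a given $k$ the possible exponents $t$ form an interval of width
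\[\delta_k=\sum_j|k_j|\ell_j+2\Bigl\lfloor\frac{r-\|k\|}2\Bigr\rfloor\ell.\]
Adding this interval to each of the $d_r$ intervals of Lemma \ref{l-heis} enlarges each of them by $\delta_k$ elements. Thus
\[|\Sigma_J^rU^r|=\sum_{\|k\|\le r}\bigl(|U^r|+d_r\delta_k\bigr)=n_r|U^r|+(h+1)n'_rd_r+\ell\,n''_rd_r.\qedhere\]
\end{proof}

When $m=1$ it remains only to add up the ranges. We do this first by a standard first-passage decomposition. A second proof, which shows why the summand has to be linear in the range, is given in the next section. Let $\Delta=(1-x)(1-3x)(1+3x^2)$.

\begin{lem}\label{l-range}
For the free group $F_2$ we have
\[\sum_{w\in F_2}\rho(w)x^{|w|}=\frac{1+x}{1-3x}\cdot\frac{\sqrt\Delta-(1+x)(1-3x)}{2x(1-3x)}.\]
\end{lem}

\begin{proof}
Call a reduced word a \emph{climb} if it reaches level $1$ for the first time with its last letter. Let $F$ be the generating function for climbs, and let $C$ be the generating function for those that do not begin with $a^{-1}$. The only climb that begins with $a$ is $a$ itself.

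A climb that begins with $a^{-1}$ consists of this letter, a climb not beginning with $a$, and a climb not beginning with $a^{-1}$. Any other climb is either $a$, or a nonzero power of $b$ followed by a climb that begins with $a^{\pm1}$. Hence
\[F-C=x(F-x)C,\qquad C=x+\frac{2x}{1-x}(x+F-C).\]
The first equation gives $F=(1-x^2)C/(1-xC)$, and the second gives $F=(1+x)(C-x)/2x$. Comparing them, we find that
\begin{equation}\label{e-C}
x(1+C^2)=(1-2x+3x^2)C,
\end{equation}
so $C^{\pm1}=(1-2x+3x^2\mp\sqrt\Delta)/2x$.

Cut a reduced word at its first visits to the levels $1,\dots,h$. This shows that the reduced words reaching level $h\ge1$ have generating function $FC^{h-1}/(1-3x)$. Summing on $h$, and doubling to account for the negative levels, we obtain $\sum_w\rho(w)x^{|w|}=WE$, where
\begin{equation}\label{e-E}
E=\frac{2(1-x)C}{(1-C)(1-xC)}.
\end{equation}
By \eqref{e-C}, we have $(1-C)(1-C^{-1})=-(1-x)(1-3x)/x$ and $(1-xC)(1-xC^{-1})=2x(1-x)$. Therefore
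\[E=\frac{1+x-C-xC^{-1}}{(1-x)(1-3x)}=\frac{\sqrt\Delta-(1+x)(1-3x)}{2x(1-3x)}.\qedhere\]
\end{proof}

\begin{thm}\label{t-main}
The group $G=G(F_2,1)$ is finitely presented, torsion-free, and linear. Its growth series is the sum of \eqref{e-main} and a rational function. In particular, it is algebraic but not rational.
\end{thm}

\begin{proof}
We have already seen that $G$ is finitely presented and linear. It is torsion-free because $N$ and $F_2$ are. For $m=1$ we have $n'_r+n''_r=2r^2$, so
\[Q:=Q_1+Q_2=\sum_{r\ge0}2r^2(8r^2+4r+1)x^r=\frac{2x(13+99x+75x^2+5x^3)}{(1-x)^5}.\]
Lemmas \ref{l-count} and \ref{l-range} give
\begin{equation}\label{e-S}
S_G(x)=(1-x)\,W\,(P+Q+QE),
\end{equation}
and the term containing $\sqrt\Delta$ is \eqref{e-main}. Since $\Delta$ has simple roots, $\sqrt\Delta$ is not rational.
\end{proof}

The table in the introduction follows from \eqref{e-S} and the values $1$, $17$, $135$, $593$, $1793$ of $|U^r|$ for $r\le4$.

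\section{A Telescoping Proof and Further Results}

We now return to $\Gamma=(\langle a\rangle\times A)*K$ and sum an arbitrary function of the range, following the method of \cite[Section 3]{gx}. Recovering the range from counts of paths confined to a strip is a classical device; see Feller \cite{feller}.

Let
\[D=1+x^2-(1-x^2)S_A\,(1-1/S_K),\]
and let $C=x+\cdots$ be the power series satisfying $x(1+C^2)=DC$. For $\Gamma=F_2$ this equation is \eqref{e-C}. Define $E$ by \eqref{e-E}, and let
\[B=\frac{C-x}{1-xC},\qquad L_k=\frac{C^k}{1+BC^k}.\]
Finally, let $Y_k=\sum_{w\in\Gamma}\max(k-\rho(w),0)\,x^{|w|}$. Thus $Y_k$ counts the pairs $(i,w)$ for which $i+I(w)\subseteq[1,k]$.

\begin{lem}\label{l-strip}
For $k\ge0$,
\[Y_k=W\bigl(k-E+E(1+B)L_k\bigr).\]
\end{lem}

\begin{proof}
Both sides vanish for $k=0$, so let $k\ge1$. Let $T$ be the $k\times k$ matrix whose $(i,j)$ entry is the generating function for the $w\in\Gamma$ with $i+I(w)\subseteq[1,k]$ and $i+\phi(w)=j$. The corresponding matrices for the two free factors are $T_1=(S_A\,x^{|i-j|})$ and $T_2=S_K\mathbf 1$, where $\mathbf 1$ is the identity matrix. By the normal form theorem, $T$ is the sum of all alternating products of $T_1-\mathbf 1$ and $T_2-\mathbf 1$, so
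\[T^{-1}=T_1^{-1}+T_2^{-1}-\mathbf 1.\]
In the same way, $1/W=1/(ZS_A)+1/S_K-1$.

Extend each vector $(y_1,\dots,y_k)$ by
\begin{equation}\label{e-boundary}
y_0=xy_1,\qquad y_{k+1}=xy_k.
\end{equation}
Then
\[(1-x^2)S_A\,(T_1^{-1}y)_i=(1+x^2)y_i-x(y_{i-1}+y_{i+1}),\]
as we check by taking $y$ to be a column of $T_1$. Hence the vector of row sums of $T$ is the unique solution of \eqref{e-boundary} and
\[Dy_i-x(y_{i-1}+y_{i+1})=(1-x^2)S_A,\qquad 1\le i\le k.\]
The constant $W$ satisfies this recurrence, and $C^{\pm i}$ satisfy its homogeneous form. So $y_i=W\bigl(1-\kappa(C^i+C^{k+1-i})\bigr)$ satisfies it for every $\kappa$. Both conditions in \eqref{e-boundary} reduce to
\[1-x=\kappa(1-xC)(1+BC^k).\]
Summing on $i$ gives
\[Y_k=W\Bigl(k-2\kappa C\,\frac{1-C^k}{1-C}\Bigr)=W\Bigl(k-E\,\frac{1-C^k}{1+BC^k}\Bigr),\]
and the last fraction is $1-(1+B)L_k$.
\end{proof}

\begin{thm}\label{t-sum}
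For every function $f$ on the nonnegative integers,
\begin{multline*}
\sum_{w\in\Gamma}f(\rho(w))x^{|w|}=Wf(0)+WE\bigl(f(1)-f(0)\bigr)\\
+WE(1+B)\sum_{h=1}^\infty\bigl(f(h+1)-2f(h)+f(h-1)\bigr)\frac{C^h}{1+BC^h}.
\end{multline*}
\end{thm}

\begin{proof}
For $h\ge1$, the difference $Y_h-Y_{h-1}$ counts the elements of range less than $h$. By Lemma \ref{l-strip}, the elements of range at least $h$ are therefore counted by $WE(1+B)(L_{h-1}-L_h)$. So the left side is
\[Wf(0)+WE(1+B)\sum_{h=1}^\infty\bigl(f(h)-f(h-1)\bigr)(L_{h-1}-L_h).\]
Since $L_h$ is divisible by $x^h$, we may collect the terms containing each $L_h$. The result follows from $(1+B)L_0=1$.
\end{proof}

For $f(h)=h$ the Lambert series cancels and the sum is $WE$. This is the second proof of Lemma \ref{l-range}.

For $f(h)=\lfloor h/m\rfloor$ with $m\ge2$ the Lambert series survives. It is simplest for the group
\[\Gamma^*=\Z^2*(\Z/2\Z),\]
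in which $A=\Z$ and $K=\Z/2\Z$ have their usual generators. Here $D=1-x$, so $C/x$ is the generating function for the Motzkin numbers, and
\begin{equation}\label{e-motzkin}
x=\frac C{1+C+C^2},\quad B=C^2,\quad E=\frac{2C(1+C^2)}{1-C^2},\quad W=\frac{(1+x)^2}{1-3x}.
\end{equation}
Let $\epsilon_m(n)$ be $1$ if $n\equiv1\pmod m$, $-1$ if $n\equiv2\pmod m$, and $0$ otherwise, and let
\[\Lambda_m(q)=\sum_{n=3}^\infty\epsilon_m(n)\frac{q^n}{1+q^n}.\]
The second difference of $\lfloor h/m\rfloor$ is $\epsilon_m(h+2)$. So for $G=G(\Gamma^*,m)$ with $m\ge2$, Lemma \ref{l-count} and Theorem \ref{t-sum} give
\begin{equation}\label{e-lambert}
S_G(x)=(1-x)W\bigl(P+Q_1+Q_2+Q_1E+Q_2E(1+C^{-2})\Lambda_m(C)\bigr).
\end{equation}

Recall that a series is \emph{D-finite} if it satisfies a linear differential equation with polynomial coefficients. Algebraic series are D-finite, and D-finite series are closed under sums, products, coefficientwise products, and algebraic substitutions \cite[Section 6.4]{stanley}.

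\begin{thm}\label{t-dichotomy}
The growth series of $G(\Gamma^*,m)$ is algebraic and irrational if $m=1$, and is not D-finite if $m\ge2$.
\end{thm}

\begin{proof}
For $m=1$ formula \eqref{e-S} still holds, and \eqref{e-motzkin} gives
\[E=\frac{1-x}x\Bigl(\frac{1-x}{\sqrt{1-2x-3x^2}}-1\Bigr),\]
which is algebraic and irrational.

Let $m\ge2$, and suppose that the growth series is D-finite. By \eqref{e-lambert} and the substitution $x=q/(1+q+q^2)$, so is $\Lambda_m(q)$. The coefficient of $q^n$ in $\Lambda_m(q)$ is an integer whose absolute value is at most the number of divisors of $n$, so it is $o(n)$. If $p\equiv1\pmod m$ is an odd prime, then the coefficient of $q^{p^k}$ is $k$, so the coefficients are unbounded.

By the P\'olya--Carlson theorem \cite{carlson}, a series with integer coefficients and radius of convergence $1$ either is rational or has the unit circle as a natural boundary. A D-finite series has only finitely many singularities, so $\Lambda_m$ is rational. Since its coefficients are $o(n)$, its poles on the unit circle are simple. But then its coefficients are bounded, a contradiction.
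\end{proof}

Direct products give further kinds of growth series.

\begin{thm}
For every $k\ge0$ there is a finitely presented group whose growth series is algebraic of degree $2^{k+1}$ over $\Q(x)$. There is also a finitely presented group whose growth series is D-finite but not algebraic.
\end{thm}

\begin{proof}
Generate a direct product by the nontrivial tuples whose entries all have length at most $1$. Its balls are then the products of the balls in the factors. Let $G=G(F_2,1)$, and let $V(x)=S_G(x)/(1-x)=\sum_n b_nx^n$.

The ball of radius $n$ in $G\times F_2^k$ has $b_n(2\cdot3^n-1)^k$ elements. The generating function of these numbers is a linear combination of $V(x),V(3x),\dots,V(3^kx)$ with nonzero coefficients. The polynomials $\Delta(3^jx)$ are multiplicatively independent modulo squares, because of their distinct irreducible factors $1+3^{2j+1}x^2$. Hence the combination has exactly $2^{k+1}$ conjugates.

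The balls in $G\times G$ are counted by $\sum_nb_n^2x^n$, which is D-finite. By \eqref{e-S}, the only singularity of $V$ in $|x|\le1/3$ is at $1/3$, where $V$ is asymptotic to an algebraic multiple of $(1-3x)^{-3/2}$. Thus $b_n\sim\gamma\,3^n\sqrt{n/\pi}$ for an algebraic number $\gamma>0$, and
\[\lim_{x\to1/9^-}(1-9x)^2\sum_nb_n^2x^n=\gamma^2/\pi.\]
If the series were algebraic, this limit would be an algebraic number.
\end{proof}

\section{A transcendental growth rate from the case $m=3$}

Little is known about the transcendence of the values of a general Lambert series. For $m=3$, however, $\epsilon_3$ is the odd Dirichlet character modulo $3$, and what survives in \eqref{e-lambert} is essentially a modular form.

We use two known results. The first is that
\[\Theta(q)=\sum_{i,j\in\Z}q^{i^2+ij+j^2}=1+6\sum_{n=1}^\infty\epsilon_3(n)\frac{q^n}{1-q^n}\]
is a modular form of weight $1$ for the congruence subgroup $\Gamma_1(3)$; see \cite[Chapter 4]{diamond}. The second is Nesterenko's theorem \cite{nesterenko}: if $q$ is algebraic and $0<|q|<1$, then the values of the normalized Eisenstein series $E_2$, $E_4$, and $E_6$ at $q$ are algebraically independent over $\Q$.

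Let $\Phi(q)=\Theta(q)-2\Theta(q^2)$. This is a modular form of weight $1$ for $\Gamma_1(6)$, and it is nonzero since $\Phi(0)=-1$. From
\[\frac{q^n}{1+q^n}=\frac{q^n}{1-q^n}-\frac{2q^{2n}}{1-q^{2n}}\]
we get
\begin{equation}\label{e-modular}
\Lambda_3(q)=\frac{\Phi(q)+1}6-\frac q{1+q}+\frac{q^2}{1+q^2}.
\end{equation}
The next lemma is a standard consequence of Nesterenko's theorem.

\begin{lem}\label{l-value}
The series $\Phi$ is algebraic over $\Q(E_4,E_6)$. If $q$ is algebraic and $0<|q|<1$, then $\Lambda_3(q)$ is transcendental.
\end{lem}

\begin{proof}
Let $d$ be the index of $\Gamma_1(6)$ in $SL_2(\Z)$, and consider the $d$ translates of $\Phi$ by coset representatives. Their elementary symmetric functions are modular forms for $SL_2(\Z)$, and hence are polynomials in $E_4$ and $E_6$. Their product is nonzero. This gives a linear relation among the monomials $\Phi^iE_4^jE_6^k$ with $i+4j+6k=d$, in which some monomial with $i=0$ has a nonzero coefficient. The monomials are power series with rational coefficients, so the space of linear relations among them has a rational basis. We may therefore take the relation to have rational coefficients. It involves $\Phi$, because $E_4$ and $E_6$ are algebraically independent. This proves the first assertion.

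Suppose that $q$ and $\Phi(q)$ are both algebraic. Then the relation becomes a polynomial equation in $E_4(q)$ and $E_6(q)$ with algebraic coefficients. It is nontrivial, since its terms of weight $d$ are exactly those with $i=0$. This contradicts Nesterenko's theorem. The second assertion now follows from \eqref{e-modular}.
\end{proof}

\begin{thm}
Let $G=G(\Gamma^*,3)$. The growth series of $G$ satisfies an algebraic differential equation but is not D-finite. The free product $G*(\Z/2\Z)$, generated by the generators of $G$ and the new involution, is a finitely presented linear group whose growth rate is transcendental.
\end{thm}

\begin{proof}
Put $q=C$, so that $x$ is a rational function of $q$. By Ramanujan's differential equations, the field $\Q(q,E_2,E_4,E_6)$ is closed under $d/dq$, and hence under $d/dx$. By \eqref{e-lambert}, \eqref{e-modular}, and Lemma \ref{l-value}, the series $S_G$ is algebraic over this field, and so are all its derivatives. The field has finite transcendence degree, so these derivatives are algebraically dependent. By Theorem \ref{t-dichotomy}, $S_G$ is not D-finite.

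A free product of two finitely generated linear groups over $\mathbb C$ is again linear over $\mathbb C$ \cite{nisnevich}. Thus $\Gamma^*$, $G$, and $G*(\Z/2\Z)$ are linear, and they are all finitely presented. By the normal form theorem, the growth series of $G*(\Z/2\Z)$ is
\begin{equation}\label{e-free}
\frac{(1+x)S_G(x)}{1-x\bigl(S_G(x)-1\bigr)}.
\end{equation}
Since $\rho(w)\le|w|$, Lemma \ref{l-count} shows that $S_G(x)$ converges for $|x|<1/3$. For $0<x<1/3$ we have $S_G(x)\ge W$, which tends to infinity as $x\to1/3$. Hence there is a unique $x_0\in(0,1/3)$ with
\[S_G(x_0)=1+1/x_0,\]
and $x_0$ is the radius of convergence of \eqref{e-free}.

The series $C$ has nonnegative coefficients and $C(1/3)=1$. So $|C|<1$ for $|x|<1/3$, and we may evaluate \eqref{e-lambert} at $x_0$. Suppose that $x_0$ is algebraic. Then $q_0=C(x_0)$ is an algebraic number in $(0,1)$, and the values of $S_G$, $W$, $E$, $P$, $Q_1$, and $Q_2$ at $x_0$ are positive algebraic numbers. It follows from \eqref{e-lambert} that $\Lambda_3(q_0)$ is algebraic, contrary to Lemma \ref{l-value}. Therefore the growth rate $1/x_0$ is transcendental.
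\end{proof}

\begin{thebibliography}{99}

\bibitem{baumslag} G. Baumslag, Wreath products and finitely presented groups, \emph{Math. Z.} \textbf{75} (1961), 22--28.

\bibitem{benson} M. Benson, Growth series of finite extensions of $\Z^n$ are rational, \emph{Invent. Math.} \textbf{73} (1983), 251--269.

\bibitem{blachere} S. Blach\`ere, Word distance on the discrete Heisenberg group, \emph{Colloq. Math.} \textbf{95} (2003), 21--36.

\bibitem{bodart} C. Bodart, A finitely presented group with transcendental spectral radius, preprint, 2024.

\bibitem{cannon} J. W. Cannon, The combinatorial structure of cocompact discrete hyperbolic groups, \emph{Geom. Dedicata} \textbf{16} (1984), 123--148.

\bibitem{carlson} F. Carlson, \"Uber Potenzreihen mit ganzzahligen Koeffizienten, \emph{Math. Z.} \textbf{9} (1921), 1--13.

\bibitem{diamond} F. Diamond and J. Shurman, \emph{A First Course in Modular Forms}, Springer, 2005.

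\bibitem{duchin} M. Duchin and M. Shapiro, The Heisenberg group is pan-rational, \emph{Adv. Math.} \textbf{346} (2019), 219--263.

\bibitem{erschler} A. Erschler, Growth rates of small cancellation groups, in \emph{Random Walks and Geometry}, de Gruyter, 2004, 421--430.

\bibitem{feller} W. Feller, The asymptotic distribution of the range of sums of independent random variables, \emph{Ann. Math. Statist.} \textbf{22} (1951), 427--432.

\bibitem{gx} I. M. Gessel and G. Xin, A combinatorial interpretation of the numbers $6\,(2n)!/n!\,(n+2)!$, \emph{J. Integer Seq.} \textbf{8} (2005), Article 05.2.3.

\bibitem{harpe} P. de la Harpe, \emph{Topics in Geometric Group Theory}, University of Chicago Press, 2000.

\bibitem{nesterenko} Yu. V. Nesterenko, Modular functions and transcendence questions, \emph{Sb. Math.} \textbf{187} (1996), 1319--1348.

\bibitem{nisnevich} V. L. Nisnevich, \"Uber Gruppen, die durch Matrizen \"uber einem kommutativen Feld isomorph darstellbar sind, \emph{Mat. Sbornik} \textbf{8} (1940), 395--403.

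\bibitem{parry} W. Parry, Growth series of some wreath products, \emph{Trans. Amer. Math. Soc.} \textbf{331} (1992), 751--759.

\bibitem{shapiro} M. Shapiro, A geometric approach to the almost convexity and growth of some nilpotent groups, \emph{Math. Ann.} \textbf{285} (1989), 601--624.

\bibitem{stanley} R. P. Stanley, \emph{Enumerative Combinatorics}, Vol.~2, Cambridge University Press, 1999.

\bibitem{stoll} M. Stoll, Rational and transcendental growth series for the higher Heisenberg groups, \emph{Invent. Math.} \textbf{126} (1996), 85--109.

\end{thebibliography}

\end{document}
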